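# An $m^{o(\log m)}$-Time Approximation Scheme for Independent and Sparse Subsets of Polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $m$ weighted polygons with $n$ vertices in total, we deterministically compute an independent set of at least $1-\varepsilon$ times the optimal weight in time $m^{\widetilde O(\varepsilon^{-3}\log^{6/7}m)}\,n^{O(1)}$. Earlier geometric schemes for general polygons guess separators made of $\Omega(\log m)$ input polygons, and so take $m^{\Omega(\log m)}$ time. Our separators are about as long, but their polygons can be named with $o(\log m)$ bits on average. For fixed $\varepsilon$, the same speedup holds for the largest subset with a given sparsity property, however the polygons cross or contain each other.

## 1. Introduction

The input is a set $\mathcal P$ of $m$ polygons in the plane, with positive weights and $n$ vertices in total. A subset is *independent* if its polygons are pairwise disjoint, and we want a heaviest one. The problem is NP-hard. Whether it has a PTAS is open even for axis-parallel rectangles.

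**Restricted shapes.** There are PTASes for fat objects [Cha03, EJS05] and for unweighted pseudo-disks [CH12]. For unweighted axis-parallel rectangles, Mitchell [Mit21] gave a polynomial-time constant-factor approximation, and Chuzhoy and Ene [CE16] gave a $(1-\varepsilon)$-approximation in time $m^{O((\log\log m/\varepsilon)^4)}$.

**Arbitrary polygons.** Building on Adamaszek and Wiese [AW13, AW14], Har-Peled [Har14] obtained a $(1-\varepsilon)$-approximation in time $m^{\mathrm{poly}(\log m,1/\varepsilon)}+m^{O(1)}n$; see also [AHW19]. Pilipczuk, van Leeuwen and Wiese [PvLW20] treated the equivalent problem of packing connected subgraphs of a planar graph. In polynomial time, the unweighted problem can be approximated within $\mathrm{OPT}^\delta$ for every fixed $\delta>0$ [CPW24].

**Recent progress.** Bonnet and Chang [BC26] gave a quasi-polynomial scheme that needs only the intersection graph, and that applies to much larger graph classes. Its running time is again $2^{\mathrm{poly}(\log m,1/\varepsilon)}$.

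The geometric schemes share a bottleneck. A balanced cut along $s$ polygons may destroy a $1/s$ fraction of the optimum, and the recursion has about $\log m$ levels. Thus $s$ is taken to be at least $\varepsilon^{-1}\log m$, and enumerating the cuts takes $m^{\Omega(s)}$ time. To our knowledge, no $m^{o(\log m)}$-time scheme was known for general polygons, even without weights.

**Our results.**

**(A) A faster scheme.** We compute a $(1-\varepsilon)$-approximation in time
$$m^{O(\varepsilon^{-3}\lambda^{9}\log^{6/7}m)}\,n^{O(1)},\qquad\text{where }\lambda=\lceil\log(\varepsilon^{-1}\lceil\log m\rceil)\rceil .$$
See Theorem 4.4. The algorithm needs the geometric representation, and it is not a PTAS.

**(B) Proxies.** A cut does not have to run along optimal polygons. It can use *proxies*, which are input polygons that behave similarly. If many of the remaining candidates are valid proxies, a short precomputed list contains one, so naming it takes few bits. If few are, then recording how they differ from the rest greatly shrinks the candidate set of a typical optimal polygon, and this cannot happen often.

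Shortening the descriptions of cuts is also the idea of Chuzhoy and Ene [CE16], who snap rectangles to coarse grids. Our potential function is analogous to the entropy used in [BC26].

**(C) Cuts with nonuniform costs.** Some proxies remain expensive, so we prove a separator lemma that accounts for description lengths. It also shortens the boundary of the current subproblem, as is done for uniform costs in [CPW24].

**(D) Extension.** For fixed $\varepsilon$, we get the same exponent for the maximum-cardinality sparse subset problems of [Har14]. We drop the assumptions made there that two boundaries cross $O(1)$ times and that no polygon contains another.

**Paper organization.** Section 2 describes the decomposition that we use, and Section 3 constructs the cuts. Section 4 contains the structural lemma and the algorithm. Section 5 treats sparse properties, and Section 6 discusses what remains open.

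## 2. Decomposing the free space into corridors

Logarithms are in base 2, polygons are closed, and $w(K)$ is the total weight of $K$.

We assume that all vertices have distinct $x$-coordinates. To arrange this, choose a common point for every intersecting pair, and join the points chosen in each polygon by a tree inside it. Replace the polygon by a thin polygonal neighborhood of this tree, and perturb. The intersection graph is unchanged, and the complexity remains polynomial. The same procedure handles any connected union of polygons and segments.

### 2.1. Walls and corridors

What follows is a vertical version of the decompositions in [KMM97, Har14, MP22].

Fix three *dummies*: the closed exterior of a large triangle, and two small triangles inside it. They are disjoint from each other and from all input polygons. The *sites* of an independent set $R$ are its polygons and the dummies. Dummies have cost zero and are not counted in $|R|$. The *free space* is the complement of the sites, and a *chord* is a maximal open vertical segment in it.

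Through each vertex of a site, draw the maximal vertical segment in the closure of the free space. This splits the free space into trapezoids. Form the graph with a node for each drawn segment and an edge for each trapezoid. It is a connected plane graph of maximum degree three, and each of its faces contains exactly one site.

Repeatedly prune the leaves of this graph. The segments that still have degree three are the *walls* of $R$. A wall consists of two chords and three points on sites, and we say that it *touches* these sites. Suppressing the nodes of degree two leaves a cubic plane multigraph with $|R|+3$ faces, so there are $2|R|+2$ walls.

The walls split the free space into $3|R|+3$ *corridors*, one for each edge of the multigraph. A corridor is an open topological disk. It has two *ends* on walls, and two *sides* on (possibly equal) sites, which touch both end walls.

**Lemma 2.1.** *Let $R$ be an independent set with positive costs $c$. Every wall $\gamma$ of $R$ can be assigned a set $\mathrm{wit}(\gamma)\subseteq R$ of at most three witnesses, such that:*

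*(A) If an independent set $R'$ contains $\mathrm{wit}(\gamma)$ and the polygons touched by $\gamma$, and no other member of $R'$ meets $\gamma$, then $\gamma$ is a wall of $R'$.*

*(B) $\sum_\gamma c(\mathrm{wit}(\gamma))=O(c(R))$ and $\sum_\gamma c(\mathrm{wit}(\gamma))^2=O\big(\sum_{p\in R}c(p)^2\big)$.*

*In particular, every wall or corridor of $R$ is a wall or corridor of a subset of at most $12$ polygons.*

*Proof.* Consider a chord of a trapezoid. If its ends lie on different sites, the corresponding edge lies on a cycle and survives the pruning. If both ends lie on one site $p$, the edge is a bridge, and the chord cuts the complement of $p$ into two parts. The edge then survives exactly when both parts contain a site. At least one part contains a dummy.

For each bridge at $\gamma$ that has a part without dummies, take a cheapest site in that part as a witness. The criterion above, applied to chords close to $\gamma$, gives (A).

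For (B), fix $x>0$. A witness of cost at least $x$ comes from a bridge of the multigraph, one side of which encloses only sites of cost at least $x$. Such sides are nested or disjoint, because none of them contains the boundary of the face of the first small dummy. (That dummy is convex, so no chord has both ends on it.) By Euler's formula, a side enclosing $j$ sites has $2j-1$ nodes. Hence the number of witnesses of cost at least $x$, counted with multiplicity, is $O(|\{p: c(p)\ge x\}|)$. Integrating over $x$ gives (B).

Finally, a corridor contains no site, so it remains a corridor in any subset for which its two end walls remain walls. ∎

### 2.2. Gates

The *cross-sections* of a corridor $C$ are the chords in the interiors of its unpruned trapezoids. They are linearly ordered along $C$, and each of them separates $C$. Every chord that lies in the interior of a trapezoid and joins two different sites is a cross-section.

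Let $v$ be a polygon disjoint from the sides of $C$. Each component of $v\cap C$ meets an interval of cross-sections. If $v\not\subseteq C$, each component reaches an end of $C$, so its interval is a prefix or a suffix. Thus the cross-sections met by $v$ form an interval or the complement of an interval. We call the at most two positions in the order where this set starts or stops the *breakpoints* of $v$.

Take a corridor of at most 12 polygons and an interval of its cross-sections, delimited by breakpoints or by ends of the corridor. The set of input polygons that meet *every* cross-section in the interval is a *gate*. There are $m^{O(1)}$ gates.

## 3. Separators, sampling, and cuts

A *fence* is a pair $(S,\Gamma)$, where $S$ is an independent set and $\Gamma$ is a set of walls of $S$. Its *faces* are the components of the complement of its sites and walls. We write $\mathcal P(\phi)$ for the set of input polygons contained in a face $\phi$. The *trivial* fence $(\emptyset,\emptyset)$ has one face, which contains every input polygon. Given costs on the polygons, the cost of a fence is $c(S)$.

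### 3.1. Cuts with nonuniform costs

We first adapt the geometric proof of the planar separator theorem [MTTV97].

**Lemma 3.1.** *Let $G$ be a planar graph with nonnegative vertex masses. Consider a family of clusters, each a vertex set inducing a connected subgraph of diameter at most $4$, such that every vertex is in $O(1)$ clusters. Let cluster $Q$ have price $a(Q)\ge0$.*

*For every fixed $\eta>0$, there is a vertex set $Z$ such that each component of $G-Z$ has at most an $\eta$ fraction of the mass, and the clusters meeting $Z$ have total price $O(\|a\|_2)$.*

*Proof.* It suffices to treat $\eta=3/4$. We can then repeat $O(1)$ times, with the mass restricted to a component that is still too heavy. If some vertex has a quarter of the mass, let $Z$ consist of that vertex.

Otherwise, use Koebe's theorem to represent the vertices by interior-disjoint caps on the unit sphere, so that adjacent vertices have tangent caps. Choose a point inside each cap, and apply a Möbius transformation that moves a centerpoint of these weighted points to the origin. Now the caps inside any open hemisphere carry at most $3/4$ of the mass.

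Let $Z$ consist of the caps met by a random great circle. Let $\varrho_Q$ be the largest radius of a cap in $Q$. The union of the caps of $Q$ has diameter $O(\varrho_Q)$, so $Q$ meets $Z$ with probability $O(\varrho_Q)$. Comparing areas gives $\sum_Q\varrho_Q^2=O(1)$. By Cauchy–Schwarz, the expected price is $O(\|a\|_2)$. ∎

**Lemma 3.2.** *Let $\phi$ be a face of a fence $(S_0,\Gamma_0)$, let $R\subseteq\mathcal P(\phi)$ be a nonempty independent set, and put $R^+=S_0\cup R$. Let $c$ be positive costs on $R^+$, let $\Delta=\|c\|_2$, and let $\mu$ be a finite measure on $\phi$. The fence can be extended by polygons and walls of $R^+$ so that:*

*(A) There are $O(\sqrt{|R^+|})$ new sites and walls, and the new sites have total cost $O(\Delta)$.*

*(B) Every resulting face $\psi\subseteq\phi$ is a corridor of $R^+$, or satisfies $\mu(\psi)\le\mu(\phi)/4$.*

*(C) Every such $\psi$ is also a face of a fence of cost at most $c(S_0)/2+O(\Delta)$, whose sites are sites of the extended fence.*

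*Proof.* By Lemma 2.1, the walls in $\Gamma_0$ are walls of $R^+$. Let $G$ have the sites, walls and corridors of $R^+$ as vertices. Join each wall to the sites it touches and the corridors it bounds, and join each corridor to its sides. This graph is planar.

For a wall $\gamma$, the cluster $Q_\gamma$ consists of $\gamma$ and the corridors it bounds, and it has *charge* $c(\mathrm{wit}(\gamma))$. For a site $p$, the cluster $Q_p$ consists of $p$ and all $Q_\gamma$ with $\gamma$ touching $p$, and it has charge $c(p)$. The price of a cluster is its charge divided by $\Delta$, plus $|R^+|^{-1/2}$. By Lemma 2.1, the prices have Euclidean norm $O(1)$.

We use two masses. The first is given by $\mu$. The second puts $c(p)$ on each $p\in S_0$. On each $\gamma\in\Gamma_0$, it puts the cost of the *old witnesses* of $\gamma$, namely those that Lemma 2.1 assigns within $S_0$. Its total is $O(c(S_0))$. Applying Lemma 3.1 to each mass, we get a set $Z$ such that every component of $G-Z$ has first mass at most $\mu(\phi)/4$ and second mass at most $c(S_0)/2$.

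*Mark* every site and wall whose cluster meets $Z$. Add these to the fence, along with the witnesses of the marked walls. The sites touched by a marked wall are marked, so the result is a fence, and (A) holds.

A corridor in $Z$ has its end walls and sides marked, so it is a face. Every other face avoids the members of $Z$, and is therefore covered by a single component of $G-Z$. This proves (B).

For (C), keep only the following parts of the extended fence:

- the walls $\gamma$ for which $Q_\gamma$ contains a corridor lying in $\psi$;
- their witnesses, using the old witnesses for unmarked walls;
- the sites $p$ for which $Q_p$ contains a corridor lying in $\psi$.

These form a fence by Lemma 2.1. They cover the boundary of $\psi$, so $\psi$ is one of its faces. Marked sites and the witnesses of marked walls cost $O(\Delta)$. An unmarked wall or site kept by the first or third rule has a cluster that avoids $Z$, so it lies in the component that covers $\psi$. Unless it is the witness of a marked wall, it belongs to the original fence, and the second mass of that component pays for it and its old witnesses. ∎

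### 3.2. Sampling

The next lemma is the standard argument of Clarkson and Shor [CS89].

**Lemma 3.3.** *Let $S_0$ and $K$ be disjoint subsets of an independent set, with $w(K)\le x\tau$ and $x\ge2$. Pick each $u\in K$ into $R$ independently, with probability $\min(1,w(u)/\tau)$. With probability at least $49/50$, we have $|R|\le100x$, and every corridor of $S_0\cup R$ meets polygons of $K$ of total weight $O(\tau\log(x+|S_0|))$.*

*Proof.* The size bound fails with probability at most $1/100$, by Markov's inequality.

Consider $D\subseteq S_0\cup K$ with $|D|\le12$, and one of its $O(1)$ corridors that is met by weight at least $y\tau$. For it to appear with $D\subseteq S_0\cup R$, all of $D\cap K$ must be picked, and no polygon meeting it may be picked. These events are independent, and the second has probability at most $e^{-y}$. The probabilities of the first, summed over $D$, total at most $(1+x+|S_0|)^{12}$. Take $y$ to be a large multiple of $\log(x+|S_0|)$. ∎

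From now on, $\varepsilon$ is smaller than a suitable absolute constant. We also assume $\varepsilon\ge1/m$, since otherwise exhaustive search takes $2^{1/\varepsilon}n^{O(1)}$ time. Set
$$L=\lceil\log m\rceil,\quad \lambda=\lceil\log(L/\varepsilon)\rceil,\quad k=\lceil L^{2/7}\rceil,\quad b=\frac{k\lambda}{\varepsilon},\quad s=\frac{L\lambda}{\varepsilon},\quad r=\lceil s^2\rceil .$$
Note that $\lambda\le b\le s$ and $\log r=O(\lambda)$.

**Lemma 3.4.** *Let $\phi$ be a face of a fence $(S_0,\Gamma_0)$ with $|S_0|\le r$, and let $K\subseteq\mathcal P(\phi)$ be a nonempty independent set. Put $t=\lambda\sqrt{b^2+|S_0|}$. There is a random extension of the fence, with $O(t)$ new sites, all from $K$, such that:*

*(A) Each $u\in K$ is a new site with probability at most $2t^2w(u)/w(K)$.*

*(B) The weight of the polygons of $K$ that meet a new wall and are not sites, summed over all new walls, is $O(w(K)/b)$.*

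*(C) Each resulting face $\psi\subseteq\phi$ meets polygons of $K$ of total weight at most $w(K)/2$. It is also a face of a fence with at most $|S_0|/2+O(t)$ sites, all of them sites of the extension.*

*Proof.* Sample $R$ by Lemma 3.3 with $\tau=w(K)/t^2$, and condition on its conclusion. This gives (A). Apply Lemma 3.2 with unit costs, and with the measure that puts $w(u)$ at a point of each $u\in K$.

A polygon of $K$ that meets a new wall and is not a site is unsampled, so it meets one of the at most three corridors at that wall. The sum in (B) is therefore $O(t\cdot\tau\lambda)=O(w(K)/b)$.

A face that is a corridor meets weight $O(\tau\lambda)$. Any other face meets weight at most $w(K)/4+O(w(K)/b)$. Together with Lemma 3.2(C), this gives (C). ∎

## 4. The approximation scheme

### 4.1. Records and short descriptions

Set
$$M_0=\lceil\alpha_1b^2\lambda^3\rceil,\qquad M=2k\lambda M_0,\qquad \beta=\alpha_2sM,\qquad T=\alpha_3\lambda^2sM,$$
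where $\alpha_1,\alpha_2,\alpha_3$ are large constants, chosen in this order. The choice of $k$ ensures that
$$M\ \ge\ k^3\ \ge\ L^{6/7}\ \ge\ L/\sqrt k. \tag{1}$$

A *region* is a set $\mathcal P(\phi)$, where $\phi$ is a face of a fence $(S,\Gamma)$. Its *size* is $1+|S|$. A gate has size $1$. A *record* $\mathcal H$ is a collection of regions and gates of total size at most $M$. There are $m^{O(M)}$ records.

The *atom* $A_{\mathcal H}(u)$ of a polygon $u$ is the set of input polygons that belong to exactly the same members of $\mathcal H$ as $u$. A record has at most $2^M$ atoms.

For every atom $A$ and $0\le j\le L$, define a set $N_j(A)\subseteq A$ as follows. If $|A|\le2^j$, let $N_j(A)=A$. Otherwise, consider all sets $Y\subseteq A$ with $|Y|\ge2^{-j}|A|$ that are atoms of some record, and let $N_j(A)$ be a greedy hitting set for them. There are $m^{O(M)}$ such sets, so $|N_j(A)|=O(2^jML)$.

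The *cost* of a polygon $p$ with respect to $\mathcal H$ is
$$c_{\mathcal H}(p)=M+\min\{j: p\in N_j(A_{\mathcal H}(p))\}\ \in[M,M+L].$$
By construction, if $Y\subseteq A$ is a singleton or an atom of some record, and $A$ is an atom of $\mathcal H$, then
$$\min_{p\in Y}c_{\mathcal H}(p)\le M+1+\log(|A|/|Y|). \tag{2}$$

Given $\mathcal H$, a polygon $p$ can be encoded by its atom, the value $j$, and its position in $N_j$. This takes $O(c_{\mathcal H}(p))$ bits. A set $S$ has $O(|S|+1)$ walls, so only $2^{O(T)}$ fences have cost at most $T$ with respect to $\mathcal H$.

A fence is *admissible* if it has cost at most $T$ with respect to some record. If $\phi$ is a face of a fence of cost at most $T$ with respect to $\mathcal H$, then
$$X(\mathcal H,\phi)=\{p\in\mathcal P(\phi): p\text{ lies in every region of }\mathcal H\}$$
is a *state*. Since $ML\le T$, there are $2^{O(T)}$ states and admissible fences, and they can be listed in $2^{O(T)}n^{O(1)}$ time.

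*Cutting* a state $X$ by a fence *collects* the sites of the fence that belong to $X$. It leaves a *part* $X\cap\mathcal P(\psi)$ for each face $\psi$, and discards the other polygons. The collected polygons meet neither each other nor the parts, and polygons in different parts are disjoint.

### 4.2. Structural lemma

A *configuration* is a triple $(\mathcal H,\phi,J)$, where $\phi$ is a face of a fence of cost at most $\beta$ with respect to $\mathcal H$, and $J\subseteq X(\mathcal H,\phi)$ is a nonempty independent set. Its *potential* is
$$\Phi=\sum_{u\in J}w(u)\log|A_{\mathcal H}(u)|\ \in[0,\,L\,w(J)].$$

**Lemma 4.1.** *Let $(\mathcal H,\phi,J)$ be a configuration in which $\mathcal H$ has size at most $M-M_0$, and let $W=w(J)$. Starting from $X(\mathcal H,\phi)$, one can repeatedly cut states by admissible fences, and keep some of the final parts. The kept parts are the states $X_i$ of configurations $(\mathcal H_i,\phi_i,J_i)$, where $J_i=J\cap X_i$, and one of the following holds. Here the loss is the weight of the polygons of $J$ that are neither collected nor in any $J_i$.*

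*(A) Recording step. Each $\mathcal H_i$ extends $\mathcal H$ by size at most $M_0$, the potentials satisfy $\sum_i\Phi_i\le\Phi-WL/k$, and the loss is $O(\varepsilon W/k)$.*

*(B) Proxy step. Each $\mathcal H_i$ equals $\mathcal H$, each $w(J_i)\le W/2$, and the loss is $O(\varepsilon W/L)$.*

The proof occupies the rest of this subsection. Write $X=X(\mathcal H,\phi)$, $A=A_{\mathcal H}$ and $c=c_{\mathcal H}$. Let $S_0$ be the set of polygons of the given fence. Since every polygon costs at least $M$, we have $|S_0|\le\alpha_2s\le r$. Put $\rho=\alpha_4\lambda W/r$, where $\alpha_4$ is a large integer constant.

#### 4.2.1. Three trees

Each node of the following trees has a *list* $K\subseteq J$, and the root has list $J$. Each internal node has a cut, obtained by applying Lemma 3.4 to its list.

**Shortening the fence.** The root of the tree $\mathcal A$ has the given fence and the face $\phi$. We cut a node as long as its fence has more than a large constant times $\lambda b$ sites. Every resulting face that contains polygons of the list becomes a child. Its list consists of those polygons, and its fence is the one from Lemma 3.4(C).

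The number of sites changes from $z$ to at most $z/2+O(\lambda b+\lambda\sqrt z)\le3z/4$. Hence $\mathcal A$ has depth $O(\lambda)$, and each leaf face is a face of a fence with $O(\lambda b)$ sites. Fix any outcome of $\mathcal A$.

**Confining polygons.** For $x\ge W/r^3$, define a random tree $\mathcal T(x)$. A node whose list is heavier than $x$ is cut using the *trivial* fence, so that $t=\lambda b$. Each face becomes a child, whose list consists of all polygons of the parent's list that *meet* the face.

The list weights at least halve at each level, so the depth is $O(\lambda)$. A wall borders at most three faces. By Lemma 3.4(B), the total list weight therefore grows by a factor of at most $1+O(1/b)$ per level, and it is $O(W)$ on every level.

Fix any outcome $\mathcal B$ of $\mathcal T(W/r^3)$. An input polygon *belongs to* a leaf if it is contained in every face on the path to that leaf. By induction along the path, we have:

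> (∗) Polygons belonging to different leaves of $\mathcal B$ are disjoint. A polygon belonging to a leaf meets only those polygons of $J$ that are in the list of that leaf, and these weigh at most $W/r^3$.

**Choosing gates.** The third tree $\mathcal G$ is a random $\mathcal T(9t^2\rho)$, with $t=\lambda b$, and with gates attached to its leaves. At a leaf with list $K$, take a sample $P$ as in Lemma 3.3, with $S_0=\emptyset$, $\tau=\rho$ and $x=9t^2$. If the conclusion of that lemma fails, attach no gates.

Otherwise, every corridor of $P$ meets weight $O(\rho\lambda)$ of $K$. Greedily split its cross-sections at breakpoints into $O(\lambda)$ intervals, so that the polygons of $K$ with a breakpoint strictly inside any one interval weigh at most $\rho/20$. Attach the gates of all these intervals. There are $O(b^2\lambda^3)$ of them.

#### 4.2.2. The recording step

Fix an outcome of $\mathcal G$. Cut $X$ according to $\mathcal A$. Then cut each resulting part according to $\mathcal B$, and then each resulting part according to $\mathcal G$. Parts containing no polygon of $J$ are dropped.

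A polygon of $J$ is lost only by meeting a new wall at a node whose list contains it. By Lemma 3.4(B), the loss is $O(\lambda W/b)=O(\varepsilon W/k)$.

If $u\in J$ reaches leaves of all three trees, let $\mathcal H_u$ be $\mathcal H$ together with:

- the region of its leaf in $\mathcal A$;
- the regions along its paths in $\mathcal B$ and $\mathcal G$;
- the gates of its leaf in $\mathcal G$.

The added size is $O(b\lambda^2+b^2\lambda^3)\le M_0$. The leaf face of $\mathcal A$ lies in $\phi$, so the final part containing $u$ is the state given by $\mathcal H_u$ and the trivial fence. The intermediate parts in $\mathcal B$ and $\mathcal G$ are states in the same way.

Every fence used above consists of polygons of $S_0$ and $O(\lambda^2(b+\sqrt s))$ others. Its cost with respect to $\mathcal H$ is at most
$$\beta+O\big(\lambda^2(b+\sqrt s)(M+L)\big)\le T,$$
using $b\le s$, $bL=ks\le sM$, and $L\le\sqrt s\,M$. So all the cuts are admissible, and the parts in $\mathcal A$ are states as well.

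Define the *class* of $u\in J$ by
$$Y(u)=\begin{cases}A_{\mathcal H_u}(u)&\text{if }u\text{ reaches leaves of all three trees},\\ \{u\}&\text{if }u\text{ is collected or lost.}\end{cases}$$
Then $Y(u)\subseteq A(u)\cap X$. Let $\ell(u)=\log(|A(u)|/|Y(u)|)\in[0,L]$. The potentials of the final parts sum to $\Phi-\sum_{u\in J}w(u)\ell(u)$. If some outcome of $\mathcal G$ has $\sum_uw(u)\ell(u)\ge WL/k$, we have alternative (A). We may therefore assume that
$$\sum_{u\in J}w(u)\ell(u)<WL/k\qquad\text{for every outcome of }\mathcal G. \tag{3}$$

#### 4.2.3. Proxies block heavy segments

A *random proxy* is generated as follows. Pick $u\in J$ with probability $w(u)/W$, pick $\mathcal G$ independently, and return a cheapest polygon of $Y(u)$.

**Lemma 4.2.** *Let $\sigma$ be a closed vertical segment that avoids the dummies and contains no vertex of an input polygon. If $\sigma$ meets polygons of $J$ of total weight at least $\rho$, then a random proxy meets $\sigma$ with probability at least $\rho/(500W)$.*

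*Proof.* Call $u\in J$ *forced* if every polygon of $Y(u)$ meets $\sigma$. It suffices to show that, with probability at least $1/100$ over $\mathcal G$, the forced polygons weigh at least $\rho/5$, or that they always weigh at least $\rho/100$.

A polygon of weight at least $\rho/100>W/r^3$ is in no leaf list of $\mathcal B$, so its class is a singleton. If such a polygon meets $\sigma$, we are done. Otherwise, shorten $\sigma$ so that the set $U\subseteq J$ of polygons meeting it has $\rho\le w(U)\le1.01\rho$.

Follow $\sigma$ down the tree $\mathcal G$. Suppose that it has reached an internal node whose list $K$ contains $U$. By Lemma 3.4(A), a site of the cut meets $\sigma$ with probability at most $2.02\,t^2\rho/w(K)$. These list weights at least halve at each level and exceed $9t^2\rho$, so the probabilities sum to less than $1/2$.

Suppose that no site of the cut meets $\sigma$. Walls are vertical and end on sites, so $\sigma$ lies in a wall or in a face. If it lies in a wall, all polygons of $U$ have singleton classes, and all are forced. If it lies in a face, the list of that child contains $U$, and we continue.

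Thus, with probability at least $1/2$, either all of $U$ is forced, or $\sigma$ reaches a leaf whose list contains $U$. In the latter case, every $u\in U$ either reaches this same leaf or has a singleton class. Consider the sample $P$ taken at this leaf.

Order $U$ by the first point at which each polygon is met when walking up $\sigma$. Call $q\in U$ *late* if the polygons before it weigh at least $\rho/2$. The late polygons weigh at least $0.49\rho$.

For a late $q$, walk down from its first point. Call a polygon $p$ *far from $q$* if we meet weight at least $\rho/4$ before first meeting $p$. The polygons far from $q$ weigh at least $0.24\rho$.

The probability that $P\cap U=\{p,q\}$, for some late $q$ and some $p$ far from $q$, is at least
$$0.49\cdot0.24\cdot\prod_{u\in U}\big(1-w(u)/\rho\big)\ \ge\ 0.49\cdot0.24\cdot e^{-1.01/0.99}\ \ge\ 1/25 .$$
With probability at least $1/50$, this happens and the conclusion of Lemma 3.3 also holds.

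Then $\sigma$ contains a chord of $P$ that joins $p$ to $q$ and meets weight at least $\rho/4$ of $U$. This chord is a cross-section, so it lies in one of the chosen intervals. A polygon that meets it and has no breakpoint strictly inside that interval belongs to the gate of the interval. Such polygons weigh at least $\rho/4-\rho/20=\rho/5$.

Each of them is forced. Indeed, its class is either a singleton or a subset of the gate, and every member of the gate meets the chord. ∎

#### 4.2.4. The proxy step

Draw $r$ independent random proxies $p_1,\dots,p_r$, and let $u_i$ be the polygon of $J$ from which $p_i$ was generated. Draw also $\alpha_4\lambda$ further polygons $p_i=u_i$ from $J$, independently and proportionally to weight. Let $R$ be the set of all the $p_i$. Then $R\subseteq X$.

**Lemma 4.3.** *With positive probability, all of the following hold:*

*(A) $R$ is independent.*

*(B) $\sum_{p\in R}c(p)^2=O(s^2M^2)$.*

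*(C) Each chord of each wall of $S_0\cup R$ meets weight less than $\rho$ of $J$.*

*(D) Each corridor of $S_0\cup R$ contains weight at most $W/2$ of $J$.*

*Proof.* (A) Suppose that $p_i$ and $p_j$ are distinct and intersect. They are not both in $J$, so assume $p_i\ne u_i$. Then $p_i$ and $u_i$ belong to the same leaf of $\mathcal B$. Either $p_j=u_j$, or $p_j$ and $u_j$ belong to a common leaf. In both cases, (∗) implies that $u_j$ is in the list of the leaf of $u_i$. For fixed $i\ne j$, this has probability at most $r^{-3}$. So (A) fails with probability $O(1/r)$.

(B) By (3), $\ell\le L$ and (1), a random proxy has $\mathbb E[\ell(u)^2]\le L^2/k\le M^2$. By (2), its expected squared cost is $O(M^2)$. The further polygons contribute $O(\lambda(M+L)^2)=O(s^2M^2)$. By Markov's inequality, (B) holds with probability at least $3/4$.

(C, D) By Lemma 2.1, each wall or corridor is defined by at most 12 polygons. Choose these among the members of $S_0$ and the draws, in one of $r^{O(1)}$ ways, and condition on the chosen draws. This determines $O(1)$ candidate walls and corridors. A candidate appears only if the other draws miss it.

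The chords of a wall contain no vertex, since the $x$-coordinates are distinct. By Lemma 4.2, applied to a closed subsegment, a chord of weight at least $\rho$ is missed with probability at most
$$\big(1-\rho/(500W)\big)^{r-12}=e^{-\Omega(\alpha_4\lambda)}.$$
A corridor containing weight more than $W/2$ is missed by the further polygons with probability at most $2^{12-\alpha_4\lambda}$. For large $\alpha_4$, the union bound shows that (A) holds but (C) or (D) fails with probability at most $1/4$. ∎

Fix such an $R$. Apply Lemma 3.2 with the costs $c$, and with the measure that puts $w(u)$ at a point of each $u\in J$. Since $\varepsilon$ is small, we have
$$\sum_{p\in S_0}c(p)^2\le(M+L)\beta\le s^2M^2 .$$
Hence $\Delta=O(sM)$, with a constant that does not depend on $\alpha_2$.

The extended fence has cost at most $\beta+O(sM)\le T$, so it is admissible. Cut $X$ by it. Each resulting face $\psi\subseteq\phi$ is a face of a fence of cost at most $\beta/2+O(sM)\le\beta$. It contains weight at most $W/2$ of $J$, by Lemmas 3.2(B) and 4.3(D). The faces that contain polygons of $J$ give the required configurations.

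A lost polygon meets a new site other than itself, or a chord of a new wall. There are $O(s)$ new sites and walls. By (∗) and Lemma 4.3(C), the loss is
$$O(s)\cdot(W/r^3+\rho)=O(\lambda W/s)=O(\varepsilon W/L).$$
This is alternative (B), and Lemma 4.1 is proved. ∎

### 4.3. The algorithm

The algorithm lists all states and admissible fences. It computes an independent set $\mathrm{sol}(X)\subseteq X$ for each state $X$, in increasing order of $|X|$.

For each admissible fence, it cuts $X$ and forms a candidate. The candidate consists of the collected polygons, together with $\mathrm{sol}(X')$ for every part $X'\subsetneq X$ that is a state. Then $\mathrm{sol}(X)$ is the heaviest candidate. The output is $\mathrm{sol}(\mathcal P)$.

The trees and random choices of Section 4.2 are used only in the analysis.

**Theorem 4.4.** *Let $\mathcal P$ be a set of $m$ weighted polygons with $n$ vertices in total, and let $0<\varepsilon\le1/2$. An independent set of weight at least $(1-\varepsilon)W_{\mathrm{opt}}$ can be computed deterministically in time*
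$$m^{O(\varepsilon^{-3}\lambda^9\log^{6/7}m)}\,n^{O(1)},\qquad \lambda=\lceil\log(\varepsilon^{-1}\lceil\log m\rceil)\rceil .$$

*Proof.* The running time is $2^{O(T)}n^{O(1)}$, and
$$T=O(\lambda^2\cdot s\cdot kb^2\lambda^4)=O(\varepsilon^{-3}\lambda^9L^{13/7}).$$

For the approximation, take an optimal solution and remove its polygons of weight less than $\varepsilon W_{\mathrm{opt}}/m$. This loses at most $\varepsilon W_{\mathrm{opt}}$. Let $J$ be what remains.

Start with the configuration given by the empty record, the trivial fence and $J$, and apply Lemma 4.1 recursively. *Abandon* a configuration once $2k\lambda$ recording steps lie above it. Since $M=2k\lambda M_0$, the lemma applies to every configuration that is not abandoned.

Whenever a state is cut by an admissible fence, its computed solution weighs at least as much as the collected polygons and the solutions of the parts that are states. (If a part equals the whole state, this is trivial.) By induction, the output weighs at least as much as all the collected polygons of $J$. It remains to bound the weight of the others.

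*Proxy steps.* Each of these halves the weight of the configuration, and $m/\varepsilon\le m^2$. So a polygon takes part in at most $2L+1$ proxy steps, and the recursion is finite. Their total loss is $O(\varepsilon)W_{\mathrm{opt}}$.

*Recording steps.* Consider the recursion below a configuration of weight $W$. Its potential is at most $LW$. No step increases the total potential, and a recording step on weight $W'$ decreases it by at least $W'L/k$. Therefore
$$\sum_{\text{recording steps}}W'\le kW. \tag{4}$$
Applied at the root, this bounds the total loss in recording steps by $O(\varepsilon)W_{\mathrm{opt}}$.

*Abandoned configurations.* By (4), at most half of the weight of any configuration takes part in $2k$ further recording steps. Applying this $\lambda$ times, the abandoned weight is at most $2^{-\lambda}W_{\mathrm{opt}}\le\varepsilon W_{\mathrm{opt}}$.

The total loss is $O(\varepsilon)W_{\mathrm{opt}}$. Dividing $\varepsilon$ by a constant completes the proof. ∎

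## 5. Extension: sparse properties

Following [Har14], consider a property $\Pi$ of sets of polygons, determined by their intersection graphs. We assume that it is:

- *hereditary*: subsets of a set with $\Pi$ have $\Pi$;
- *mergeable*: if two sets have $\Pi$ and no polygon of one meets a polygon of the other, then their union has $\Pi$;
- *sparse*: for some constant $0<\delta\le1$, a set $Y$ with $\Pi$ has $O(|Y|^{2-\delta})$ intersecting pairs;
- *checkable* on a set $Y$ in time $2^{|Y|^{O(1)}}$.

Examples are having a planar intersection graph, and having one with no $K_{2,2}$ subgraph.

We use the following theorem of Matoušek [Mat14]. Every intersection graph of curves in the plane with $e\ge2$ edges has a set of $O(\sqrt e\log e)$ vertices whose removal leaves components with at most two thirds of the vertices. Intersection graphs of polygons are of this kind.

**Theorem 5.1.** *For such a property $\Pi$ and any $m$ polygons with $n$ vertices in total, a subset with $\Pi$ of at least $1-\varepsilon$ times the maximum cardinality can be computed in time $m^{\mathrm{poly}(1/\varepsilon)\,\lambda^9\log^{6/7}m}\,n^{O(1)}$.*

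*Proof.* Let $\mathcal O$ be a largest set with $\Pi$. Every $Y\subseteq\mathcal O$ is sparse, so its intersection graph has a balanced separator of size $O(|Y|^{1-\delta/3})$. Remove separators recursively, until all components have at most $q$ polygons. Summing a geometric series over the component sizes shows that $O(|\mathcal O|q^{-\delta/3})$ polygons are removed. This is at most $\varepsilon|\mathcal O|/2$ for some $q=O(\varepsilon^{-3/\delta})$.

Now create an object for every set of at most $q$ input polygons that has $\Pi$ and has a connected union. The object is this union, and its weight is the cardinality of the set. There are at most $(m+1)^q$ objects, and the procedure at the start of Section 2 converts them to polygons.

The components found above form an independent set of objects of weight at least $(1-\varepsilon/2)|\mathcal O|$. Conversely, by mergeability, every independent set of objects gives a set with $\Pi$ whose cardinality is its weight. Apply Theorem 4.4 with $\varepsilon/2$. ∎

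Theorem 5.1 concerns cardinality only. With arbitrary weights, the first step of its proof does not apply.

## 6. Conclusions

The main open problem is still whether independent set of polygons has a PTAS. We neither prove nor refute this. Theorem 4.4 does show that the $\log m$ levels of a separator hierarchy do not force $m^{\Omega(\log m)}$ running time.

The exponent $6/7$ balances two costs. A record has size about $k^3$, because it has about $k$ rounds with about $k^2$ gates each. A proxy costs about $L/\sqrt k$ bits, although its average excess $\ell$ is only $L/k$, because Lemma 3.2 depends on the Euclidean norm of the costs. We do not expect either bound to be tight. Natural next targets are running time $m^{\mathrm{poly}(\log\log m,1/\varepsilon)}$, as is known for unweighted rectangles, and an $m^{o(\log m)}$-time scheme that uses only the intersection graph.
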